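\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bI}{\mathbb I}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}\newcommand{\bU}{\mathbb U}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\Qb}{\bar{\mathbb Q}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}
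\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Tr}{Tr}
\newcommand{\pr}{\mathrm{pr}}\newcommand{\vol}{\mathrm{vol}}

\title{$p$-adic $L$-functions for $\GL(n)\times\GL(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $p$-adic $L$-functions for $f\times\sigma$, where $f$ is an ordinary newform or a Hida family and $\sigma$ is any cohomological cuspidal representation of $\GL(n)$, in the range where $f$ has the dominant weight. Nothing is assumed about $\sigma$ at $p$, and $\sigma$ need not be self-dual or of regular weight. The periods do not depend on $\sigma$, and all these $p$-adic $L$-functions come from one cohomology class with coefficients in measures on $\GL(n,\bZ_p)$. The class is built from a Speh representation. We compute the archimedean zeta integrals and obtain the interpolation factors predicted by Coates and Perrin-Riou.
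\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Liu2}, Z.~Liu constructs $p$-adic $L$-functions for Hida families on $\GSp(4)\times\GL(2)$ in one region of weights, with both factors ordinary. When the modular form has large weight compared with the other factor, the conjectures of Coates, Perrin-Riou and Panchishkin \cite{CPR,Co,Pa} predict something stronger. Ordinarity of the modular form should suffice, and the other factor should enter neither the hypotheses at $p$ nor the period. Loeffler \cite{Lo} calls such convolutions half-ordinary and treats $\GL(2)\times\GL(2)$. In this paper, we construct half-ordinary $p$-adic $L$-functions for $\GL(n)\times\GL(2)$ for every $n\geq2$.

Let $p$ be an odd prime. We identify $\Qb_p$ with $\bC$, and $\cO$ denotes the integer ring of a finite extension of $\bQ_p$, enlarged when necessary. Let $W_\lambda$ be the algebraic representation of $\GL(n)$ of highest weight $\lambda=(\lambda_1\geq\dots\geq\lambda_n)$. A cuspidal representation $\sigma$ of $\GL(n,\bA)$, not necessarily unitary, has \emph{weight} $\lambda$ if
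\[
H^*\big(\mathfrak{gl}_n,\bR_{>0}\SO(n);\sigma_\infty\otimes W_\lambda^\vee\big)\neq0 .
\]
A \emph{sign} of $\sigma$ is an eigenvalue of $\mathrm O(n)/\SO(n)$ on this space. For $N$ prime to $p$, we say that $\sigma$ has \emph{tame level} $N$ if it has a nonzero vector fixed by the principal congruence subgroup $K(N)\subset\GL(n,\hat\bZ^p)$. Let $S$ be the set of places dividing $Np\infty$.

Let $f$ be an ordinary newform of weight $k$ and character $\chi_f$. Let $\eta$ be the unramified character of $\bQ_p^\times$ sending $p$ to the unit $U_p$-eigenvalue attached to $f$. Put
\[
L^S(s,f\times\sigma)=\prod_{v\notin S}\det\big(1-A_v(f)\otimes A_v(\sigma)v^{-s}\big)^{-1},
\]
where $A_v(f)$ has characteristic polynomial $X^2-a_v(f)X+\chi_f(v)v^{k-1}$ and $A_v(\sigma)$ is the Satake parameter. We consider the weights
\begin{equation}\label{eq:box}
0\leq\lambda_n\leq\lambda_1\leq k-n-1 .
\end{equation}
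This condition says that $k-1$ exceeds the spread $\lambda_1-\lambda_n+n-1$ of the Hodge weights of $\sigma$, and that $s=\frac{n+1}2$ is critical. Twisting $\sigma$ by powers of $|\det|$ within \eqref{eq:box} gives all the critical points. Define
\begin{equation}\label{eq:D}
D^S(f\times\sigma)=\prod_{j=1}^n\frac{\Gamma(\lambda_j+n+1-j)}{(2\pi i)^{\lambda_j+n+1-j}}\cdot
\left.\frac{L^S(s,f\times\sigma)}{\gamma(s,\sigma_p\otimes\eta,\psi_p)}\right|_{s=\frac{n+1}{2}},
\end{equation}
with $\gamma$ the Godement--Jacquet factor. Up to a constant, the factors multiplying $L^S$ are the modified Euler factors at $\infty$ and $p$ of \cite{CPR,Co}.

\begin{thm}\label{thm:main}
Let $n\geq2$, and let $N_0$ be prime to $p$. Let $N\geq3$ be prime to $p$ and divisible by a sufficiently high power of $N_0$ (see \S\ref{sec:setup}).
\begin{enumerate}
\item Let $f$ be an ordinary newform of tame level $N_0$ and weight $k\geq n+1$. There exist $\Omega_f^\pm\in\bC^\times$ such that, for every cohomological cuspidal $\sigma$ on $\GL(n)$ of tame level $N$ and every sign $\epsilon$ of $\sigma$, there is a bounded measure $\cL^S_{f,\sigma}\in\cO[[\bZ_p^\times]]\otimes_\cO\Qb_p$ with
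\[
\cL^S_{f,\sigma}(\kappa)=\frac{D^S(f\times\sigma_\kappa)}{\Omega_f^{\epsilon\kappa(-1)}}\in\Qb .
\]
\item Let $\mathbf f$ be a primitive cuspidal Hida family of tame level $N_0$ with normal coefficient ring $\bI$. For all $\sigma,\epsilon$ as in \textup{(1)}, there is $\cL^S_{\mathbf f,\sigma}\in\bI[[\bZ_p^\times]]\otimes_\cO\Qb_p$ with
\[
\cL^S_{\mathbf f,\sigma}(x,\kappa)=c_x^{\epsilon\kappa(-1)}\cdot\frac{D^S(f_x\times\sigma_\kappa)}{\Omega_{f_x}^{\epsilon\kappa(-1)}} .
\]
\end{enumerate}
Here
\begin{itemize}
\item[--] $\kappa(z)=z^j\chi(z)$ with $j\in\bZ$ and $\chi$ of finite order, and $\sigma_\kappa=\sigma\otimes\chi_\bA|\cdot|^j$, where $\chi_\bA$ is the finite order Hecke character unramified outside $p\infty$ which restricts to $\chi$ on $\bZ_p^\times$,
\item[--] the formulas hold for every $\kappa$ such that the weight of $\sigma_\kappa$ satisfies \eqref{eq:box},
\item[--] $x$ is a classical point of weight at least $n+1$, outside a finite set, and $f_x$ is the associated newform,
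\item[--] $c_x^\pm\in\Qb_p^\times$ are $p$-adic periods. Neither they nor the finite set depend on $\sigma$ or $\kappa$.
\end{itemize}
\end{thm}

We deduce this from a theorem which treats all $\sigma$ at once. Put $K_0=\GL(n,\bZ_p)$ and
\[
Y=\GL(n,\bQ)\backslash\GL(n,\bA)/\bR_{>0}\SO(n)K(N)K_0,\qquad d=\dim Y .
\]
A class $\cK\in H^d(Y\times Y,\cO[[K_0]])$ acts as a correspondence. It gives maps $\alpha\mapsto\cK*\alpha$ from $H^q_c(Y,\cN)$ to $H^q(Y,\cN)$, functorial in the compact $\cO[[K_0]]$-module $\cN$ (see \S\ref{sec:trans}).

\begin{thm}\label{thm:kernel}
Let $f,N$ be as in Theorem~\ref{thm:main}\textup{(1)}. There exist $\Omega_f^\pm\in\bC^\times$ and $\cK_f\in H^d(Y\times Y,\cO[[K_0]])$ with the following property. If $\sigma$ has tame level $N$ and weight satisfying \eqref{eq:box}, and $\alpha$ is a nonzero cuspidal class of type $\sigma$ and sign $\epsilon$, of any degree and any level at $p$ (see \S\ref{sec:notation}), then
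\[
\cK_f*\alpha=\frac{D^S(f\times\sigma)}{\Omega_f^\epsilon}\cdot\alpha
\qquad\text{and}\qquad \frac{D^S(f\times\sigma)}{\Omega_f^\epsilon}\in\Qb .
\]
\end{thm}

Thus $\cK_f$ is an analogue of the Mazur--Swinnerton-Dyer measure of $f$, with $\bZ_p^\times$ replaced by $\GL(n,\bZ_p)$. In \S\ref{sec:cor} we deduce congruences between the $p$-adic $L$-functions of different $\sigma$, and a non-vanishing result for central values.

We compare these results with earlier work. The case $n=2$ goes back to Hida \cite{Hi}, and was extended to universal deformation families in \cite{Lo}. For $\GSp(4)\times\GL(2)$, the constructions of \cite{Liu1,Liu2,LR} concern region (D) and that of \cite{LPSZ} concerns region (F). Theorem~\ref{thm:main} with $n=4$ applies to the transfer \cite{GT} of a Siegel eigenform of general type and weight $(l_1,l_2)$, $l_2\geq3$. It covers the remaining region (A), where $k\geq l_1+l_2-1$, with no condition on the Siegel form at $p$. (See \cite{GOR} for recent conjectures involving this region.) The modular symbols for $\GL(n+1)\times\GL(n)$ \cite{KMS,Ja} require interlacing weights, and their periods depend on both factors. When $f$ has complex multiplication and $\sigma$ comes from a unitary group, our $L$-values are accessible by the doubling method \cite{EHLS}. For $n\geq3$ and $f$ without complex multiplication, we know of no earlier construction with a cyclotomic variable which allows arbitrary $\sigma_p$. The algebraicity assertion is known in many cases; see \cite{BH,FM,Ch}.

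Our starting point is the Godement--Jacquet type integral of Ginzburg \cite{Gi} and Kaplan \cite{Ka}, an offshoot of the generalized doubling method \cite{CFGK}. Its kernel is the restriction to $\GL(n)\times\GL(n)$ of the Speh representation of $\GL(2n)$ attached to $f$. We observe that the Speh representation has cohomology in degree $d+1$. Integrating along a line therefore gives a class of degree $d$ on $Y\times Y$. Ordinarity lets us lift the Speh class to coefficients in measures, as in \cite{AS}. The lift is not compactly supported, but the relevant boundary cohomology vanishes below degree $n^2>d+1$, so the integration can be done integrally. The cycle is the one used by Ash and Ginzburg \cite{AG} for cusp forms on $\GL(2n)$.

In \cite{Liu2} the archimedean integrals are found by $p$-adic interpolation. Ours can be computed directly. After integration over a unipotent group, only the highest weight vector of the minimal $K$-type survives, and the archimedean zeta operator turns out to be a scalar. This step is an archimedean instance of the transition between the Shalika and Zelevinsky models studied by Lapid and Mao \cite{LM}.

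Three things are not done here. As in \cite{Liu2}, the Euler factors at the primes dividing $N$ are omitted. We do not express $\Omega_f^\pm$ through the periods of the motive of $f$. Finally, we do not show that $\cK_f$ acts through the Hecke algebra of $\GL(n)$, as Loeffler's conjecture over deformation rings would suggest.

\section{Notation and review of Speh representations}

\subsection{Notation}\label{sec:notation}
Let $\psi$ be the character of $\bQ\backslash\bA$ with $\psi_\infty(x)=e^{2\pi ix}$. Additive Haar measures are self-dual, and $\GL(n,\bZ_v)$ has volume $1$. Put
\[
R=\frac{n(n+1)}2=d+1,\qquad m=k-n-1\geq0 .
\]
Let $G=\GL(2n)$ and $H=\GL(n)\times\GL(n)$. Let $P=HU$ and $\bar P=H\bar U$ be the upper and lower block triangular subgroups, and write $u(X)=\left[\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right]$.

For characters $\chi_1,\chi_2$ of $\bQ_v^\times$, let $I(\chi_1,\chi_2)$ be the space of smooth functions on $G(\bQ_v)$ with
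\[
F\left(\left[\begin{smallmatrix}A&0\\C&D\end{smallmatrix}\right]g\right)=\chi_1(\det A)\chi_2(\det D)|\det A^{-1}D|^{n/2}F(g).
\]
We identify $F$ with the function $\varphi(X)=F(u(X))$ on $M_n(\bQ_v)$. For invertible $g$ put
\[
\hat\varphi(g)=\int_{M_n(\bQ_v)}\varphi(X)\psi_v(-\Tr gX)\,dX,\qquad \ell_v(\varphi)=\hat\varphi(1).
\]
At a finite place this means the stable limit of the integrals over large lattices. A change of variable gives
\begin{equation}\label{eq:ell}
\ell_v(\diag(g,h)\varphi)=\chi_1(\det g)\chi_2(\det h)|\det h^{-1}g|^{n/2}\hat\varphi(h^{-1}g).
\end{equation}

Let $V_m$ be the span of the products of $m$ maximal minors of an $n\times2n$ matrix $x$, with $G$ acting by right translation. Its highest weight is $(m,\dots,m,0,\dots,0)$. Setting $x=(1,X)$ identifies $V_m$ with the span of the products of at most $m$ minors of $X$. So $V_m$ contains the matrix coefficients of $W_\lambda(X)$ whenever \eqref{eq:box} holds.

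Let $K=K^pK_p\subset\GL(r,\bA_f)$ be a neat open compact subgroup. A $K_p$-module $\cN$ defines a local system on $\GL(r,\bQ)\backslash\GL(r,\bA)/\SO(r)K$. Its sections are the $\cN$-valued functions $s$, locally constant in $g_\infty$, with $s(\gamma gk)=k_p^{-1}s(g)$. Dividing by $\bR_{>0}$ does not change the cohomology. We write $\tilde Y$ for the space with $\tilde Y/\bR_{>0}=Y$.

Let $\fp_r$ be the space of complex symmetric $r\times r$ matrices. Let $W$ be an algebraic representation, $\tau_p$ a smooth finite dimensional representation of $K_p$, and $\Pi$ a space of automorphic forms on which $\bR_{>0}$ acts as on $W$. An element
\[
\alpha\in\Hom_{\SO(r)\times K_p}\big(\wedge^q(\fp_r/\bC)\otimes W\otimes\tau_p,\ \Pi^{K^p}\big)
\]
defines a $q$-form with values in $(W\otimes\tau_p)^\vee$, given in the left invariant frame by
\begin{equation}\label{eq:form}
g\longmapsto\big(e\otimes w\otimes y\mapsto\alpha(e\otimes g_\infty^{-1}g_pw\otimes y)(g)\big).
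\end{equation}
Suppose that $K=K(N)K_0$, that $\Pi=\sigma$ is cuspidal of weight $\lambda$, and that $W=W_\lambda$. Then these forms are closed and rapidly decreasing. They define classes in $H^q_c$, whose images in $H^q$ are nonzero if $\alpha\neq0$ \cite{Bo}. We call them \emph{cuspidal classes of type $\sigma$}. Taking $\tau_p\subset\sigma_p$, we see that every $\sigma$ of tame level $N$ has such classes. The \emph{sign} of a class is its eigenvalue under right translation by $e_0=\diag(-1,1,\dots,1)\in\GL(n,\bR)$.

\subsection{Review of Speh representations}\label{sec:speh}
Let $\pi$ be the cuspidal representation of $\GL(2,\bA)$ whose contragredient has Satake parameters $v^{-n/2}A_v(f)$. The infinitesimal character of $\pi_\infty$ is $(m+\frac n2,-\frac n2)$. The central character $\omega$ of $\pi$ has $\omega_\infty=|\cdot|^m\mathrm{sgn}^k$, and its $p$-adic avatar $\hat\omega(z)=\omega(z)(z_p/z_\infty)^m$ takes values in $\cO^\times$. Each $\pi_v$ is essentially tempered. Since $f$ is ordinary and $k\geq3$, the representation $\pi_p$ is the irreducible principal series attached to
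\[
\mu=\omega_p\eta|\cdot|^{n/2},\qquad\nu=\eta^{-1}|\cdot|^{-n/2}.
\]

Let $\Delta=\Delta(\pi,n)$ be the Speh representation, the irreducible quotient of $\pi|\cdot|^{\frac{n-1}2}\times\dots\times\pi|\cdot|^{\frac{1-n}2}$. We use the following known facts.

\begin{itemize}
\item[(S1)] $\Delta$ occurs once in the discrete spectrum of $G$ modulo the center. Every discrete representation of a general linear group whose cuspidal support consists of representations $\pi|\cdot|^s$ is of the form $\Delta(\pi,n')|\cdot|^{s'}$ \cite{MW}. In view of the cuspidal support, forms in $\Delta$ have zero constant term along Borel subgroups.
\item[(S2)] If $v$ is finite and $\pi_v$ is the principal series attached to $\chi_1,\chi_2$, then $\Delta_v\cong I(\chi_1,\chi_2)$. (The latter is irreducible, being unitarily induced up to a twist, and it has the Langlands parameter of $\Delta_v$.)
\item[(S3)] The Fourier coefficient $\ell(\Phi)=\int_{M_n(\bQ)\backslash M_n(\bA)}\Phi(u(X))\psi(-\Tr X)\,dX$ is nonzero on $\Delta$. For every $v$, the space of continuous $(U(\bQ_v),\psi_v\circ\Tr)$-equivariant functionals on $\Delta_v$ is one dimensional \cite{JL,CFGK,CFGoK}.
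\item[(S4)] $\Delta_\infty$ is a subrepresentation of $I(|\cdot|^{-n/2},|\cdot|^{m+n/2}\mathrm{sgn}^k)$, and its minimal $\SO(2n)$-types have highest weights $(k,\dots,k,\pm k)$ \cite{BSS,SS}. Its cohomology with coefficients in $V_m^\vee$ vanishes below degree $R$. In degree $R$ it is
\[
\cH=\Hom_{\SO(2n)}\big(\wedge^R(\fp_{2n}/\bC)\otimes V_m,\Delta_\infty\big).
\]
This space is spanned by the projections onto the two minimal types, which are exchanged by $\iota=\diag(e_0,1)$ \cite{Sp,VZ}.
\end{itemize}

By (S3) we have $\ell=\otimes_v\ell_v$. At $p$ and $\infty$ we take the functionals of \S\ref{sec:notation}, with $\Delta_p=I(\mu,\nu)$. At $v\notin S$ we scale $\ell_v$ to be $1$ on the spherical vector. The remaining factor is a functional $\ell_N$ on $\Delta_N=\otimes_{v|N}\Delta_v$. By uniqueness, the diagonal $\GL(n,\bA)$ acts on $\ell$ by an automorphic character. By \eqref{eq:ell} at the unramified places,
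\begin{equation}\label{eq:shalika}
\ell(\diag(h,h)\Phi)=\omega(\det h)\ell(\Phi).
\end{equation}

\subsection{The Speh part of the cohomology}
Let $Y_G=G(\bQ)\backslash G(\bA)/\SO(2n)K$ with $K$ neat and maximal outside $S$. Let $\theta$ be the system of spherical Hecke eigenvalues of $\Delta$ outside $S$. A subscript $\theta$ denotes the generalized eigenspace.

\begin{prop}\label{prop:franke}
We have $H^R(Y_G,V_m^\vee)_\theta=\cH\otimes\Delta_f^K$.
\end{prop}

\begin{proof}
By \cite[Theorems 14 and 18]{Fr} and \cite{FS}, the cohomology is computed by automorphic forms and decomposes according to cuspidal support. Moreover, the forms with a given support have a finite filtration whose graded pieces are built from representations $\mathrm{Ind}_Q^G(\Pi\otimes\mathrm{Sym}(\mathfrak a_Q))$. Here $\Pi$ is a discrete representation of the Levi subgroup, twisted by an exponent in the closed positive chamber. By \cite{JS}, $\theta$ determines the cuspidal support. By (S1),
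\[
\Pi=\Delta(\pi,n_1)|\cdot|^{s_1}\otimes\dots\otimes\Delta(\pi,n_r)|\cdot|^{s_r},
\]
where the factors cut the string $\frac{n-1}2,\dots,\frac{1-n}2$ into consecutive segments, in decreasing order. The piece with $r=1$ is $\Delta$.

By \cite[III.3.3]{BW} and (S4) for the factors, the cohomology of a piece vanishes below degree $l+\sum_in_i(n_i+1)/2$, where $l$ is the length of the relevant Kostant representative. This length counts the pairs $y>y'$ of entries of the infinitesimal character with $y$ in an earlier block than $y'$. Two factors $\pi|\cdot|^j,\pi|\cdot|^{j'}$ with $j>j'$ in different blocks give three such pairs. So the bound is at least $R+2\sum_{i<j}n_in_j$. The pieces with $r>1$ thus have no cohomology in degrees at most $R+1$, and the proposition follows.
\end{proof}

\section{The measure on $\GL(n,\bZ_p)$}

\subsection{The setup}\label{sec:setup}
We require that $N_0\mid N$ and that $\Delta_N$ contain a vector $\varphi^0$, fixed by the principal congruence subgroup of level $N$, with $\ell_N(\varphi^0)\neq0$. This holds once $N$ is divisible by a power of $N_0$ depending only on $n$ and $N_0$. Indeed, if $\pi_v$ is a principal series, take the characteristic function of $M_n(\bZ_v)$ in the model (S2). The discrete series $\pi_v$ of bounded conductor are finite in number up to unramified twist, and one vector serves for all these twists.

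Let $\varphi^\natural$ be the average of $\psi(-\Tr X)u(X)\varphi^0$ over $X\in\prod_{v|N}N^{-1}M_n(\bZ_v)$. It is a finite combination of translates of $\varphi^0$ with coefficients in $\cO$. It is fixed by a neat open compact subgroup $K_G^p\subset G(\bA_f^p)$, which contains $K(N)\times K(N)$ and can be chosen to depend only on $N$.

For $g\in\prod_{v|N}M_n(\bQ_v)$, consider the coinvariants of $\Delta_N$ for the character $u(X)\mapsto\psi(\Tr gX)$. The image of $\varphi^\natural$ in them is that of $\varphi^0$ if $g\equiv1\bmod N$, and is zero otherwise. We draw three conclusions.
\begin{itemize}
\item[(T1)] The image of $\varphi^\natural$ is zero whenever $g$ is not invertible.
\item[(T2)] $\ell_N(\diag(g,1)\varphi^\natural)$ is $\ell_N(\varphi^0)$ if $g\equiv1\bmod N$, and is zero otherwise.
\item[(T3)] $\varphi^\natural$ depends only on the number $\ell_N(\varphi^0)$. This follows from (T1), (T2) and (S3), since a smooth vector is determined by its images in all the twisted coinvariants.
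\end{itemize}

Let $J\subset G(\bZ_p)$ be the preimage of $P(\mathbb F_p)$. For large $r$, let $\cS_r\subset I(\mu,\nu)$ be the $J$-stable space of functions on $M_n(\bZ_p)/p^r$, extended by zero. Take $\Theta\in\cH$ at $\infty$, the inclusion $\cS_r\subset\Delta_p$ at $p$, the vector $\varphi^\natural$ at $N$, and spherical vectors elsewhere. By \eqref{eq:form} we get a closed form $\Xi_r$ of level $K_G^pJ$, with class
\[
\beta_r(\Theta,\varphi^0)\in H^R\big(Y_G,(V_m\otimes\cS_r)^\vee\big).
\]
These classes are compatible as $r$ varies.

\subsection{Lifting to measures}\label{sec:lift}
Consider continuous functions $F:\bar P(\bQ_p)J\to\cO$ with
\begin{equation}\label{eq:cont}
F\left(\left[\begin{smallmatrix}A&0\\C&D\end{smallmatrix}\right]g\right)=(\hat\omega_p\eta)(\det A)\,\eta^{-1}(\det D)\,F(g).
\end{equation}
Both characters take values in $\cO^\times$, because $f$ is ordinary. Restriction to $U(\bZ_p)$ identifies the space $\cC$ of these functions with $C(M_n(\bZ_p),\cO)$. Let $\cD$ be the dual compact module of measures.

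Put $t=\diag(p1_n,1_n)$. Then $J$ and $t^{-1}$ act on $\cC$ by right translation, and $(t^{-1}\varphi)(X)$ is a unit times $\varphi(pX)$. So the monoid generated by $J$ and $t$ acts on $\cD$, and $\bU_p=[JtJ]$ acts on cohomology. Multiplication of functions embeds $V_m\otimes\cS_r$ in $\cC\otimes\Qb_p$, as a subspace stable under $J$ and $t^{-1}$. For $\varphi$ in this subspace we have
\begin{equation}\label{eq:Up}
\varphi=\sum_{u\in U(\bZ/p)}ut\cdot\big((ut)^{-1}\varphi\big)\big|_{M_n(\bZ_p)}\qquad\text{in }V_m\otimes\Delta_p ,
\end{equation}
as the terms are the restrictions of $\varphi$ to the cosets of $pM_n(\bZ_p)$. This says that $\bU_p\beta_r=\beta_r$.

\begin{prop}\label{prop:lift}
The map
\[
H^R(Y_G,\cD)^{\bU_p=1}\otimes\Qb_p\longrightarrow H^R\big(Y_G,(V_m\otimes\cS_r)^\vee\big)^{\bU_p=1}
\]
is bijective. Hence there is a unique $\bU_p$-fixed class $\beta(\Theta,\varphi^0)$ mapping to $\beta_r(\Theta,\varphi^0)$ for all large $r$. It is a Hecke eigenclass with eigenvalues $\theta$.
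\end{prop}

\begin{proof}
Let $\cD_0\subset\cD$ be the annihilator of $V_m\otimes\cS_r$. Its elements kill the constant function. For $\varphi\in\cC$, the functions $\varphi(p^jX)$ tend uniformly to a constant. So every open $J$-submodule $\cD'$ of $\cD_0$ contains $t^j\cD_0$ for large $j$. For such $j$, the operator $\bU_p^j=[Jt^jJ]$ maps $H^*(Y_G,\cD_0)$ into the image of $H^*(Y_G,\cD')$. Thus $\bU_p$ is topologically nilpotent on the compact module $H^*(Y_G,\cD_0)$, and $1-\bU_p$ is invertible on it. The long exact sequence gives the first assertion. The others follow from uniqueness.
\end{proof}

\subsection{Transgression}\label{sec:trans}
Let $J'\subset J$ be the preimage of $H(\mathbb F_p)$. In this subsection and the next, $Y_G$ has level $K=K_G^pJ'$. The group $J'$ preserves the open subset $K_0\subset M_n(\bZ_p)$. So the module $\cD^\times$ of measures on $K_0$ is a $J'$-stable direct summand of $\cD$. For $Q=P,\bar P$, put
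\[
Y_Q=Q(\bQ)\backslash\big(G(\bR)\times G(\bA_f^p)\times Q(\bQ_p)J'\big)/\SO(2n)K .
\]
The natural map $\tilde Y\times\tilde Y\to Y_G$ factors through both $Y_P$ and $Y_{\bar P}$.

\begin{lem}\label{lem:vanish}
We have $H^j(Y_Q,\cD^\times)=0$ for $j<n^2$.
\end{lem}

\begin{proof}
Each component of $Y_Q$ is a classifying space for an arithmetic subgroup $\Gamma\subset Q(\bQ)$. The intersection $L$ of $\Gamma$ with the unipotent radical $U_Q$ is a lattice of rank $n^2$. It acts on $\cD^\times$ through an isomorphism $L\otimes\bZ_p\cong U_Q(\bQ_p)\cap J'$.

The group $U_Q(\bQ_p)\cap J'$ acts on $K_0$ by translating $X$ if $Q=P$, and by translating $X^{-1}$ if $Q=\bar P$. In both cases the action is free with finitely many orbits. Hence $\cD^\times$ is finite free over $\cO[[L\otimes\bZ_p]]$. The Koszul complex gives $H^j(L,\cD^\times)=0$ for $j<n^2$, and the Hochschild--Serre spectral sequence finishes the proof.
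\end{proof}

For a $J'$-module $\cV$, let $H^*_{\rm rel}(\cV)$ be the relative cohomology of the map $Y_P\sqcup Y_{\bar P}\to Y_G$. A class is represented by a cocycle $c$ on $Y_G$ together with cochains $b$ on $Y_P$ and $\bar b$ on $Y_{\bar P}$ whose coboundaries are the pullbacks of $c$. There is an exact sequence, Hecke equivariant outside $S$,
\begin{equation}\label{eq:les}
H^{R-1}(Y_P\sqcup Y_{\bar P},\cV)\to H^R_{\rm rel}(\cV)\to H^R(Y_G,\cV)\to H^R(Y_P\sqcup Y_{\bar P},\cV).
\end{equation}
Define
\[
\partial:H^R_{\rm rel}(\cV)\to H^d(Y\times Y,\cV),\qquad(c,b,\bar b)\mapsto(\bar b-b)|_{\tilde Y\times\tilde Y}.
\]
As $n\geq2$, we have $R<n^2$. So $H^R_{\rm rel}(\cD^\times)=H^R(Y_G,\cD^\times)$ by Lemma~\ref{lem:vanish}.

Let $(g,h)\in K_0\times K_0$ act on $\cO[[K_0]]$ by $X\mapsto gXh^{-1}$. By \eqref{eq:cont}, $\cD^\times$ is the twist of this module by $\hat\omega(\det g)^{-1}$. Multiplication by the function $(g,h)\mapsto\hat\omega(\det g)^{-1}$ on $H(\bA)$ therefore identifies the two local systems. Given a class $\beta$ of degree $R$ and level $K_G^pJ$ with coefficients in $\cD$, we pull it back to level $K_G^pJ'$, project to $\cD^\times$, apply $\partial$ and make this identification. We obtain
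\[
\cK(\beta)\in H^d(Y\times Y,\cO[[K_0]]).
\]

For a compact $\cO[[K_0]]$-module $\cN$, the map $X\otimes y\mapsto X^{-1}y$ is a morphism of local systems $\cO[[K_0]]\otimes\pr_1^*\cN\to\pr_2^*\cN$. Using it, we put
\[
\cK*\alpha=\pr_{2*}(\cK\cup\pr_1^*\alpha)\in H^q(Y,\cN)\qquad\text{for }\alpha\in H^q_c(Y,\cN).
\]

\subsection{The interpolation formula I}
Let $\alpha$ be a cuspidal class of type $\sigma$ with coefficients $\cN=(W_\lambda\otimes\tau_p)^\vee$, where $\lambda$ satisfies \eqref{eq:box}. We first define the archimedean zeta operator.

Fix a volume element $\vol\in\wedge^R\fp_n^*$, and embed $\fp_n\oplus\fp_n$ in $\fp_{2n}$. To a functional $L=L_1\otimes L_2$ on $\wedge^R\fp_{2n}\otimes V_m$ we attach an endomorphism $B(L)=B_1\otimes B_2$ of $\wedge^q\fp_n^*\otimes W_\lambda^\vee$ as follows.
\begin{itemize}
\item[--] On $\fp_n\oplus\fp_n$, the component of bidegree $(R,q)$ of $L_1\wedge\pr_1^*\xi$ is $\pr_1^*\vol\wedge\pr_2^*(B_1\xi)$.
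\item[--] $B_2$ is obtained by applying $L_2$ to the entries of the transpose of $W_\lambda(X)$.
\end{itemize}
Extend $B$ linearly. For $g\in\GL(n,\bR)$ let $L_g(e)=\ell_\infty(\diag(g,1)\Theta(e))$, and put
\begin{equation}\label{eq:T}
T_s(\Theta)=\int_{\GL(n,\bR)}B(L_g)\otimes\sigma_\infty(g)\ \omega_\infty^{-1}(\det g)|\det g|^s\,dg .
\end{equation}
This operator acts on $(\wedge^q\fp_n^*\otimes W_\lambda^\vee\otimes\sigma_\infty)^{\SO(n)}$. It converges for $\mathrm{Re}(s)\gg0$, because $L_g$ is bounded and rapidly decreasing on $M_n(\bR)$ (see \S\ref{sec:Ktype}).

\begin{thm}\label{thm:I}
The differential form
\[
\alpha_s=\vol(K(N))\,\ell_N(\varphi^0)\cdot\frac{L^S(s+\frac{n+1}2,f\times\sigma)}{\gamma(s+\frac{n+1}2,\sigma_p\otimes\eta,\psi_p)}\cdot T_s(\Theta)\alpha
\]
extends to an entire function of $s$, and $\alpha_0$ represents $\cK(\beta(\Theta,\varphi^0))*\alpha$.
\end{thm}

\begin{proof}
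Let $\cS_r^\times\subset\cS_r$ be the subspace of functions supported on $K_0$, and put $\cV=(V_m\otimes\cS_r^\times)^\vee$. For large $r$, the matrix coefficients of $W_\lambda\otimes\tau_p$ lie in $V_m\otimes\cS_r^\times$. So $\cK(\beta)*\alpha$ depends only on the image of $\beta$ in $H^R_{\rm rel}(\cV)$. This image lies in $H^R_{\rm rel}(\cV)_\theta$ and lifts the class of the $\cV$-valued form $\Xi$ obtained from $\Xi_r$.

\emph{Step 1: any lift of $[\Xi]$ to $H^R_{\rm rel}(\cV)_\theta$ gives the same answer.} By \eqref{eq:les}, the images under $\partial$ of two such lifts differ by restrictions of classes in $H^d(Y_Q,\cV)_\theta$. In characteristic zero, the cohomology of $Y_Q$ is induced from a module on which $U_Q(\bQ_v)$ acts trivially for $v\notin S$. So restriction to $Y\times Y$ intertwines the Hecke operators of $G$ with their Satake transforms on $H$.

By \cite{Fr}, an eigensystem in the restricted class belongs to a pair of isobaric representations of $\GL(n,\bA)$. After twisting by $|\cdot|^{\pm n/2}$, their sum has the Satake parameters of $\Delta$. By \cite{JS}, the first member of the pair is an isobaric sum of twists of $\pi$. Such a class pairs to zero with $\alpha$ unless $n=2$ and $\sigma^\vee$ is a twist of $\pi$. That case does not occur, since $\lambda_1-\lambda_2+1<k-1$.

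\emph{Step 2: constant terms.} Let $\Phi\in\Delta$ have $p$-component in $\cS_r^\times$. We claim that $\Phi_Q(g)=0$ whenever $g_p\in Q(\bQ_p)J'$.

The support of the $p$-component is a compact subset of the open $Q(\bQ_p)$-orbit in $\bar P\backslash G$, and $U_Q$ acts simply transitively on this orbit. Translation by $g_p$ preserves this property, so we may assume $g_p=1$. The $U_Q$-coinvariants of the compactly supported functions on the orbit form a line, on which $\SL(n,\bQ_p)^2$ acts trivially. So the function $h\mapsto\Phi_Q(hg)$ on $H(\bQ)\backslash H(\bA)$ is right invariant under $\SL(n,\bQ_p)^2$. By strong approximation it is invariant under $\SL(n,\bA)^2$. Hence $\Phi_Q(g)$ equals a constant term along a Borel subgroup, which vanishes by (S1).

\emph{Step 3: a de Rham lift.} Put $a_y=\diag(y1_n,1_n)$ for $y>0$. Write points of $G(\bR)/\SO(2n)$ as $b\,\SO(2n)$ with $b\in Q(\bR)$. Then $b\mapsto ba_y$ defines a flow on $Y_Q$, which commutes with the Hecke operators. Let $E$ be its generating vector field.

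Expand the coefficients of $\Xi$ in Fourier series along $U_Q$. The constant terms vanish by Step 2. Integrating the other terms by parts and using uniform moderate growth, we see that $\Xi$ and its derivatives decrease rapidly along the flow, as $y\to\infty$ for $Q=P$ and as $y\to0$ for $Q=\bar P$. The bounds are polynomial in the height of the starting point. So
\[
b=-\int_1^\infty i_E(a_y^*\Xi)\frac{dy}y,\qquad\bar b=\int_0^1i_E(a_y^*\Xi)\frac{dy}y
\]
are primitives of $\Xi$, and $(\Xi,b,\bar b)$ is a lift with eigenvalues $\theta$.

On $\tilde Y\times\tilde Y$ both flows scale the first factor. Thus $\bar b-b$ is the integral of $\Xi$ along the fibers of $\tilde Y\to Y$ in the first variable, and it has moderate growth. The cuspidal form $\alpha$ differs from a compactly supported form by the differential of a rapidly decreasing form \cite{Bo}. It follows that $\cK(\beta)*\alpha$ is represented by the value at $s=0$ of the entire function
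\begin{equation}\label{eq:fiber}
\int_{g\in\tilde Y}\Xi(g,h)\wedge\alpha(g)\ \hat\omega(\det g)^{-1}|\det h^{-1}g|^s .
\end{equation}

\emph{Step 4: unfolding.} The matrix coefficient map $(W_\lambda^\vee\otimes\det^m)\boxtimes W_\lambda\to V_m$ is $H$-equivariant. So in \eqref{eq:fiber} the factors $g_\infty^{-1}g_p$ of \eqref{eq:form} cancel, except for $\det(g_\infty^{-1}g_p)^m$, which turns $\hat\omega^{-1}$ into $\omega^{-1}$. The coefficients of \eqref{eq:fiber} are therefore sums of integrals
\[
Z_s(h)=\int_{\GL(n,\bQ)\backslash\GL(n,\bA)}\Phi(\diag(g,h))\,\xi(g)\,\omega^{-1}(\det g)|\det h^{-1}g|^s\,dg,\qquad\xi\in\sigma .
\]
By (T1), only invertible frequencies occur in the Fourier expansion of $\Phi$ along $U$ at points of $H(\bA)$. That is,
\[
\Phi(\diag(g,h))=\sum_{\gamma\in\GL(n,\bQ)}\ell(\diag(\gamma g,h)\Phi).
\]
Using \eqref{eq:shalika}, we get for $\mathrm{Re}(s)\gg0$
\[
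Z_s=\int_{\GL(n,\bA)}\ell(\diag(g,1)\Phi)\,\omega^{-1}(\det g)|\det g|^s\,\sigma(g)\xi\,dg .
\]
This is a product of local operators applied to $\xi$. The formulas below show that it converges absolutely, which justifies the unfolding.

\emph{Step 5: the local operators.} At $\infty$ we get $T_s(\Theta)$, by the definition of $B$. At the primes dividing $N$ we get $\vol(K(N))\ell_N(\varphi^0)$, by (T2).

Let $v\notin S$ and $\Delta_v=I(\chi_1,\chi_2)$. Let $\mathbf 1$ be the characteristic function of $M_n(\bZ_v)$. A spherical vector is given by the convergent integral
\[
\varphi(X)=\int_{\GL(n,\bQ_v)}\mathbf 1(h)\mathbf 1(hX)\,\chi_2\chi_1^{-1}(\det h)|\det h|^n\,dh .
\]
Its Fourier transform is $\hat\varphi(g)=\int\mathbf 1(h)\mathbf 1(gh^{-1})\chi_2\chi_1^{-1}(\det h)\,dh$. By \eqref{eq:ell}, the function $\ell_v(\diag(g,1)\varphi)$ is the convolution of the two functions $\mathbf 1(g)\chi_i(\det g)|\det g|^{n/2}$. Its value at $1$ is $1$. By the unramified computation of \cite{GJ}, the local operator acts on the spherical vector by
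\[
L(s+\tfrac12,\sigma_v\otimes\chi_2^{-1})\,L(s+\tfrac12,\sigma_v\otimes\chi_1^{-1})=L_v(s+\tfrac{n+1}2,f\times\sigma).
\]

At $p$, let $\varphi\in\cS_r^\times$. By \eqref{eq:ell} and the local functional equation of \cite{GJ}, the local operator is
\[
\int\hat\varphi(g)\,(\sigma_p\otimes\eta)(g)|\det g|^{s+n}dg
=\gamma(s+\tfrac{n+1}2,\sigma_p\otimes\eta,\psi_p)^{-1}\int_{K_0}\varphi(X)\sigma_p(X^{-1})\,dX .
\]
Let $y_a$ be a basis of $\tau_p$. To evaluate \eqref{eq:fiber} on $y\in\tau_p$, we take $\varphi(X)=\langle y_a^*,\tau_p(X)y\rangle$, apply the operator to the image of $y_a$ in $\sigma_p$, and sum over $a$. The integral over $K_0$ then returns the image of $y$. So the contribution at $p$ is $\gamma^{-1}$, whatever $\tau_p$ is.
\end{proof}

\section{The archimedean zeta integral}

\subsection{The minimal $K$-type}\label{sec:Ktype}
As a representation of $\SO(2n)$, the induced representation in (S4) is the space of smooth functions $F$ on real $n\times2n$ matrices of rank $n$ with $F(hx)=(\det h)^{-k}|\det h|^{1-n}F(x)$. It is multiplicity free, and $\varphi(X)=F(1,X)$. The type $\tau$ of highest weight $(k,\dots,k)$ is spanned by
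\[
F_z(x)=\det(xz)^k\det(x\,{}^tx)^{-k-\frac{n-1}2},\qquad z\in\SO(2n)z_0,\quad z_0=\begin{bmatrix}1_n\\i1_n\end{bmatrix}.
\]
We use the torus of rotations $r_\vartheta=\left[\begin{smallmatrix}\cos\vartheta&\sin\vartheta\\-\sin\vartheta&\cos\vartheta\end{smallmatrix}\right]$ with $\vartheta$ diagonal. Then $F_{z_0}$ is a highest weight vector.

Every $\varphi$ and each of its derivatives is bounded by a multiple of $\det(1+X\,{}^tX)^{-(k+n-1)/2}$. This function is integrable, because $k\geq n+1$ and $\det(1+X\,{}^tX)^{-n}dX$ is the invariant measure on the Grassmannian. So $\hat\varphi$ is continuous and rapidly decreasing on all of $M_n(\bR)$. By \eqref{eq:ell}, $\ell_\infty(\diag(g,1)\varphi)=\hat\varphi(g)$.

\begin{lem}\label{lem:sing}
If $\varphi\in\tau$ and $\det g=0$, then $\hat\varphi(g)=0$.
\end{lem}

\begin{proof}
After a rotation, the last column of $g$ is zero. It then suffices to show that the integral of $F_z(1,X)$ over the last row of $X$ vanishes.

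Let $L\subset\bR^{2n}$ be the span of the first $n-1$ rows of $(1,X)$. Let $y$ be the orthogonal projection of the last row to $L^\perp\cong\bR^{n+1}$. It runs over an affine hyperplane $l(y)=1$, with $l$ linear. We have $\det((1,X)z)=y\cdot\zeta$, where $\zeta$ is a combination of the columns of $z$ and is orthogonal to $L$. The columns of $z$ span an isotropic subspace. So $\zeta\cdot\zeta=0$, and $(y\cdot\zeta)^k$ is a harmonic polynomial on $L^\perp$. Up to constants, our integral is
\[
\int_{l(y)=1}(y\cdot\zeta)^k|y|^{-2k-n+1}dy=c\int_{|y|=1}(y\cdot\zeta)^k\,l(y)^{k-2}\,dy ,
\]
by central projection to the sphere. A spherical harmonic of degree $k$ is orthogonal to the polynomials of degree $k-2$.
\end{proof}

Let $\fn$ be the space of strictly upper triangular real matrices. For $\varphi\in\tau$, let $\varphi^+$ be the coefficient of $F_{z_0}$ in its weight decomposition.

\begin{lem}\label{lem:abel}
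There is a constant $C>0$ such that, for $\varphi\in\tau$ and $a=\diag(a_1,\dots,a_n)$ with $a_2,\dots,a_n>0$,
\[
\int_\fn\hat\varphi(a+Z)\,dZ=\begin{cases}C\varphi^+\prod_ja_j^{k-1}e^{-2\pi a_j},&a_1>0,\\0,&a_1<0.\end{cases}
\]
\end{lem}

\begin{proof}
For diagonal $x$ put $\varphi^\flat(x)=\int_\fn\varphi(x+Z)\,dZ$. The annihilator of $\fn$ under the trace form is the space of upper triangular matrices. By Fourier inversion, for every diagonal $a$,
\begin{equation}\label{eq:slice}
\int_\fn\hat\varphi(a+Z)\,dZ=\int_{\bR^n}\varphi^\flat(x)e^{-2\pi i\sum a_jx_j}dx .
\end{equation}
To justify this, note that a bounded translation changes $\det(1+X\,{}^tX)$ by a bounded factor. So $\varphi$ is integrable on every affine subspace, locally uniformly.

Let $\varphi$ have weight $(l_1,\dots,l_n)$, so that $|l_j|\leq k$. Let $|\vartheta_j|<\pi/2$. The map
\[
Z\longmapsto(\cos\vartheta-Z\sin\vartheta)^{-1}(\sin\vartheta+Z\cos\vartheta)
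\]
is a bijection from $\fn$ to $\tan\vartheta+\fn$. Filtering by superdiagonals, we find that its Jacobian is $\prod_{i<j}(\cos\vartheta_i\cos\vartheta_j)^{-1}$. The automorphy factor of $r_\vartheta$ on $\fn$ is $\prod_j(\cos\vartheta_j)^{1-n-k}$. Hence
\[
(r_\vartheta\varphi)^\flat(0)=\prod_j(\cos\vartheta_j)^{-k}\cdot\varphi^\flat(\tan\vartheta).
\]
It follows that
\[
\varphi^\flat(x)=\varphi^\flat(0)\prod_jh_{l_j}(x_j),\qquad\text{where } h_l(\tan\vartheta)=e^{il\vartheta}\cos^k\vartheta .
\]

For $|l|<k$ we have
\[
\int_\bR h_l(x)\,dx=\frac{\pi\,\Gamma(k-1)}{2^{k-2}\Gamma(\frac{k+l}2)\Gamma(\frac{k-l}2)}\neq0 .
\]
On the other hand, \eqref{eq:slice} vanishes on the hyperplane $a_j=0$ by Lemma~\ref{lem:sing}. So $\varphi^\flat=0$ unless $l_j=\pm k$ for every $j$.

Now $h_{\pm k}(x)=(1\mp ix)^{-k}$. Its Fourier transform is $(2\pi)^k\Gamma(k)^{-1}|a|^{k-1}e^{-2\pi|a|}$ for $\pm a>0$, and zero otherwise. If $a_1<0$, only the weight $(-k,k,\dots,k)$ could contribute, and it is not a weight of $\tau$. If $a_1>0$, only the highest weight contributes. For $F_{z_0}$ we have $\det(1+iZ)=1$ on $\fn$, so $\varphi^\flat(0)>0$.
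\end{proof}

\subsection{The zeta operator is a scalar}
Let $\Theta_0\in\cH$ be the projection onto $\tau$. The functional $L^+(e)=\Theta_0(e)^+$ is an extreme weight vector in the dual of $\wedge^R\fp_{2n}\otimes V_m$. After scaling, it is $L_1^+\otimes L_2^+$, where $L_1^+$ is the pullback of $\vol$ under $A\mapsto{}^t\bar z_0A\bar z_0$, and $L_2^+$ is evaluation at $x={}^t\bar z_0$, that is, at $X=-i1_n$. (The functionals $L_1^+$ and $L_2^+$ extract the components of weight $(n+1,\dots,n+1)$ and $(m,\dots,m)$, and $n+1+m=k$.)

On $\fp_n\oplus\fp_n$ we have $L_1^+=(\pr_1-\pr_2)^*\vol$. So $L_1^+\wedge\pr_1^*\xi=L_1^+\wedge\pr_2^*\xi$, whose component of bidegree $(R,q)$ is $\pr_1^*\vol\wedge\pr_2^*\xi$. Therefore
\begin{equation}\label{eq:B}
B(L^+)=(-i)^{\lambda_1+\dots+\lambda_n}\cdot\mathrm{id}.
\end{equation}

\begin{prop}\label{prop:arch}
Put $x_j=\lambda_j+n+1-j$. There is $c_{n,k}\neq0$, depending only on $n$ and $k$, such that $T_s(\Theta_0)$ is multiplication by
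\[
c_{n,k}\prod_{j=1}^ni^{-x_j}(2\pi)^{-s-x_j}\Gamma(s+x_j).
\]
\end{prop}

\begin{proof}
By Casselman's subrepresentation theorem, we may replace $\sigma_\infty$ by a principal series with the same infinitesimal character, induced from the upper triangular subgroup. Let $\mathrm{ev}$ be evaluation at $1$. For $b=a+Z$ with $a$ positive diagonal and $Z\in\fn$,
\[
\mathrm{ev}\circ\sigma_\infty(b)=\prod_ja_j^{y_j+\frac{n+1}2-j}\cdot\mathrm{ev},
\]
where $(y_j)$ is a permutation of $(\lambda_j+\frac{n+1}2-j)$. An $\SO(n)$-invariant tensor $\alpha$ is determined by $\mathrm{ev}(\alpha)$.

Applied to $\alpha$, the integrand in \eqref{eq:T} is right $\SO(n)$-invariant. So we may integrate over the matrices $a+Z$ with $a_2,\dots,a_n>0$, for the left Haar measure $\prod_j|a_j|^{j-n}\,dZ\,d^\times a$. By Lemma~\ref{lem:abel}, $\int_\fn L_{a+Z}\,dZ$ vanishes for $a_1<0$, and equals $C\prod_ja_j^{k-1}e^{-2\pi a_j}\cdot L^+$ for $a_1>0$. The total exponent of $a_j$ is
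\[
(k-1)+(j-n)+\big(y_j+\tfrac{n+1}2-j\big)+(s-m)=s+y_j+\tfrac{n+1}2 .
\]
Together with \eqref{eq:B}, this gives
\[
\mathrm{ev}(T_s(\Theta_0)\alpha)=C'(-i)^{\sum\lambda_j}\prod_j\int_0^\infty a^{s+y_j+\frac{n+1}2}e^{-2\pi a}\,d^\times a\cdot\mathrm{ev}(\alpha)
\]
with $C'\neq0$ depending only on $n$ and $k$. The numbers $y_j+\frac{n+1}2$ are a permutation of the $x_j$.
\end{proof}

\subsection{The interpolation formula II}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
By Theorem~\ref{thm:I} and Proposition~\ref{prop:arch}, the value \eqref{eq:D} is finite, and
\[
\cK(\beta(\Theta_0,\varphi^0))*\alpha=c_{n,k}\vol(K(N))\ell_N(\varphi^0)\cdot D^S(f\times\sigma)\,\alpha .
\]
The element $\iota$ acts on $Y\times Y$ as $e_0\times1$. It changes the orientation by a sign depending only on $n$, and it multiplies $\hat\omega(\det g)$ by $(-1)^{n+1}$. So replacing $\Theta_0$ by $\iota\Theta_0$ multiplies the right side by $\epsilon_n\epsilon$, where $\epsilon$ is the sign of $\alpha$ and $\epsilon_n=\pm1$ depends only on $n$. Put
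\[
\Theta^\pm=\tfrac12(\Theta_0\pm\epsilon_n\iota\Theta_0).
\]
The displayed formula holds for $\Theta^\pm$ on classes of sign $\pm$, and $\Theta^\pm$ gives zero on classes of the other sign.

By Proposition~\ref{prop:franke}, $\Theta^\pm\otimes\Delta_f$ is cut out in cohomology by $\iota$ and by Hecke operators with algebraic eigenvalues. So it is defined over $\Qb$. The irreducible representations $\Delta_p$ and $\Delta_v$, $v\notin S$, have $\Qb$-structures given by the $\Qb$-valued sections and by the spherical vectors. By Schur's lemma, $\Delta_N$ is the space of equivariant maps from their tensor product to $\Theta^\pm\otimes\Delta_f$, so it inherits a $\Qb$-structure. Choose a rational vector $\varphi^0_\pm$ of level $N$ with $\ell_N(\varphi^0_\pm)\neq0$. Then all the classes $\beta_r(\Theta^\pm,\varphi_\pm^0)$ are defined over $\Qb$.

After multiplying $\varphi^0_\pm$ by a power of $p$, the class $\beta(\Theta^\pm,\varphi_\pm^0)$ comes from a class $\beta_f^\pm\in H^R(Y_G,\cD)$. The required formula holds with
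\[
\cK_f=\cK(\beta_f^+)+\cK(\beta_f^-),\qquad\Omega_f^\pm=\big(c_{n,k}\vol(K(N))\ell_N(\varphi^0_\pm)\big)^{-1}.
\]

It remains to prove algebraicity. The sequence \eqref{eq:les} for $\cV=(V_m\otimes\cS_r^\times)^\vee$ is defined over $\Qb$. The class of $\Xi$ is rational and lifts to $H^R_{\rm rel}(\cV)_\theta$, so it has a rational lift there. By Step 1 of the proof of Theorem~\ref{thm:I}, we may use this lift to compute $\cK_f*\alpha$. We obtain a map $H^q_c(Y,\cN)\to H^q(Y,\cN)$ defined over $\Qb$.

The cuspidal classes of type $\sigma$ and sign $\epsilon$ form a subspace defined over $\Qb$. Indeed, by \cite{Fr,JS} the eigensystem of $\sigma$ occurs neither in the Eisenstein cohomology nor in the boundary cohomology, so this subspace is a full Hecke and sign eigenspace. On it, our rational map is $D^S(f\times\sigma)/\Omega_f^\epsilon$ times the natural injection. Hence this number is algebraic.
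\end{proof}

\section{Hida families and the $p$-adic $L$-function}

\subsection{Variation of the measure}
Let $\mathbf f,\bI$ be as in Theorem~\ref{thm:main}(2). The characters $\eta,\hat\omega$ and the eigenvalues $\theta$ attached to the newforms $f_x$ are specializations of $\bI$-valued ones. For $\theta$, note that the eigenvalues are polynomials over $\bZ[1/v]$, independent of $x$, in $a_v(f_x)$ and $\det A_v(f_x)^{\pm1}$.

Formula \eqref{eq:cont} thus defines a module $\cD_\bI$ of $\bI$-valued measures. The constructions of \S\ref{sec:trans} apply to it without change, and they commute with specialization.

\begin{prop}\label{prop:family}
There is $\cK_{\mathbf f}\in H^d(Y\times Y,\bI[[K_0]])$ whose specialization at $x$ is
\[
c_x^+\cK(\beta_{f_x}^+)+c_x^-\cK(\beta_{f_x}^-),\qquad c_x^\pm\in\Qb_p^\times,
\]
for all but finitely many classical points $x$ of weight at least $n+1$.
\end{prop}

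\begin{proof}
We first show, for a fixed $x$, that a $\bU_p$-fixed element $\Psi\in\Hom_J(\cS_r,\Delta_p)$ is a multiple of the inclusion. Iterating \eqref{eq:Up}, we see that $\Psi$ is determined by $\Psi(\mathbf 1)\in\Delta_p^{U(\bZ_p)}$. This vector is an eigenvector of $\sum_uut$, with the same nonzero eigenvalue as $\mathbf 1$. Such eigenvectors inject into the Jacquet module of $\Delta_p$ along $U$.

By the geometric lemma, the Jacquet module has graded pieces indexed by $0\leq j\leq n$, and the piece $j=0$ is the line spanned by $\mathbf 1$. The eigenvalue of $t$ on the $j$-th piece differs from that on this line by $(\nu(p)/\mu(p))^jp^e$ with $|e|\leq j(n-j)$. The valuation of $\nu(p)/\mu(p)$ is $k-1\geq n$, so this factor is not $1$ for $j>0$. This proves the claim.

Fix a sign $\pm$. At principal tame level $N$ and level $J$ at $p$, let $E_x\subset H^R(Y_G,\cD)\otimes\Qb_p$ be the subspace on which $\bU_p=1$, the Hecke operators act by $\theta$, and $\iota$ acts as on $\Theta^\pm$. By the claim and Propositions~\ref{prop:franke} and~\ref{prop:lift} (valid at any tame level), $E_x$ is identified with the space of vectors of level $N$ in $\Delta_N$. By (T3), its image under the operator $\natural$ of \S\ref{sec:setup} is the line spanned by $\beta_{f_x}^\pm$.

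We now use the usual control argument. The module $\cD_\bI$ is an inverse limit of finite modules over the monoid generated by $J$ and $t$, so the ordinary projector $\lim\bU_p^{j!}$ is defined. Modulo the maximal ideal of $\bI$, the constant function spans a stable line in $\cC$. As in Proposition~\ref{prop:lift}, $\bU_p$ is topologically nilpotent on the cohomology of its annihilator. By the topological Nakayama lemma, the ordinary parts $\mathbf H^j$ of $H^j(Y_G,\cD_\bI)$ are finitely generated over $\bI$.

Let $w$ generate the prime of the Iwasawa algebra below $x$. Multiplication by $w$ on $\cD_\bI$ gives an exact sequence
\[
0\to\mathbf H^R/w\to H^R(Y_G,\cD_\bI/w)^{\rm ord}\to\mathbf H^{R+1}[w]\to0 .
\]
So, after inverting $p$, the formation of $\mathbf H^R$ commutes with specialization at all but finitely many $x$. The same holds for kernels and images of maps between finitely generated modules over the Dedekind domain $\bI[1/p]$.

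Let $\mathbf E\subset\mathbf H^R$ be the submodule defined by the same conditions as $E_x$. Finitely many Hecke operators suffice to define it. Then $\mathbf E^\natural$ specializes to the line $E_x^\natural$ for all but finitely many of our $x$, so it has rank one. Choose a non-torsion element $\boldsymbol\beta^\pm\in\mathbf E^\natural$. For all but finitely many $x$, it specializes to $c_x^\pm\beta_{f_x}^\pm$ with $c_x^\pm\neq0$. Put $\cK_{\mathbf f}=\cK(\boldsymbol\beta^+)+\cK(\boldsymbol\beta^-)$.
\end{proof}

\subsection{The $p$-adic $L$-function}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma$ have weight $\lambda$. Choose a $K_0$-stable lattice $\cN$ in some $(W_\lambda\otimes\tau_p)^\vee$, and a class $\alpha\in H^q_c(Y,\cN)$ which is rationally a nonzero cuspidal class of type $\sigma$ and sign $\epsilon$. By Poincar\'e duality there is $\alpha'\in H^{d-q}_c(Y,\cN^\vee)$ with $\langle\alpha,\alpha'\rangle\neq0$.

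Let $[\det]$ be the composite of the determinant with the tautological character
\[
\bQ^\times\backslash\bA^\times/\bR_{>0}\hat\bZ^{p,\times}=\bZ_p^\times\longrightarrow\cO[[\bZ_p^\times]]^\times .
\]
It is a global section of a rank one local system of $\cO[[\bZ_p^\times]]$-modules on $Y$. Define
\begin{equation}\label{eq:Lp}
\cL^S_{f,\sigma}=\frac{\big\langle\cK_f*(\alpha\cdot[\det]),\ \alpha'\cdot[\det]^{-1}\big\rangle}{\langle\alpha,\alpha'\rangle}\in\cO[[\bZ_p^\times]][1/p].
\end{equation}
At $\kappa(z)=z^j\chi(z)$, the tautological character specializes to $z\mapsto\chi_\bA(z)|z|^j(z_p/z_\infty)^j$. By \eqref{eq:form}, $\alpha\cdot[\det]$ specializes to a cuspidal class of type $\sigma_\kappa$ and sign $\epsilon\kappa(-1)$. So (1) follows from Theorem~\ref{thm:kernel}. Replacing $\cK_f$ in \eqref{eq:Lp} by the class $\cK_{\mathbf f}$ of Proposition~\ref{prop:family} gives (2).
\end{proof}

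\subsection{Two consequences}\label{sec:cor}
Let $\varpi$ be a uniformizer of $\cO$. In the following corollary, the two representations may have different weights and different levels at $p$.

\begin{cor}
Let $\cN$ be a $K_0$-stable lattice in a finite direct sum of modules $(W_\lambda\otimes\tau_p)^\vee$ with weights satisfying \eqref{eq:box}. Let $\alpha_1,\alpha_2\in H^q_c(Y,\cN)$ be cuspidal classes of types $\sigma_1,\sigma_2$ and of the same sign. Suppose that $\alpha_1\equiv\alpha_2\bmod\varpi^r$ with $r\geq1$, and that the image of $\alpha_1$ in $H^q(Y,\cN)/\mathrm{torsion}$ is not divisible by $\varpi$. Then $\cL^S_{f,\sigma_1}$ and $\cL^S_{f,\sigma_2}$ lie in $\cO[[\bZ_p^\times]]$ and are congruent modulo $\varpi^r$.
\end{cor}

\begin{proof}
By Poincar\'e duality we can choose $\alpha'$ with $\langle\alpha_1,\alpha'\rangle=1$. Each measure is determined by its interpolation property, so we may compute both by \eqref{eq:Lp} with this $\alpha'$. The numerators are integral and congruent modulo $\varpi^r$, and the denominators are congruent to $1$.
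\end{proof}

\begin{cor}
Let $\sigma$ be cuspidal of weight $\lambda$, and let $\mathbf f$ be a primitive cuspidal Hida family. For all but finitely many classical points $x$ of weight $k\geq\lambda_1-\lambda_n+n+1$, the following holds. For all but finitely many finite order characters $\chi$ of $\bZ_p^\times$, every critical value of $L(s,f_x\times\sigma\otimes\chi_\bA)$ is nonzero. This includes the weight $k=\lambda_1-\lambda_n+n+1$, where the only critical value is the central one.
\end{cor}

\begin{proof}
Take $x$ of large weight $k$, put $j=k-n-1-\lambda_1$, and let $\chi$ be highly ramified. Then the $L$-value in $D^S(f_x\times\sigma_\kappa)$ lies in the range of absolute convergence, and the $\gamma$-factor is an $\varepsilon$-factor. So $\cL^S_{\mathbf f,\sigma}$ is nonzero on each of the $p-1$ components of $\bI[[\bZ_p^\times]]$. For all but finitely many $x$, its specialization at $x$ is therefore nonzero on each component. By the Weierstrass preparation theorem, this specialization has only finitely many zeros.
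\end{proof}

\end{document}
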